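\documentclass[10pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{defn}[thm]{Definition}

\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\ga}{\gamma}
\newcommand{\de}{\delta}
\newcommand{\ep}{\epsilon}
\newcommand{\ka}{\kappa}
\newcommand{\la}{\lambda}
\newcommand{\si}{\sigma}
\newcommand{\om}{\omega}
\newcommand{\Ga}{\Gamma}
\newcommand{\De}{\Delta}
\newcommand{\La}{\Lambda}
\newcommand{\pa}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{{\mathbb T^2}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\ts}{{\tilde t}}
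\newcommand{\norm}[1]{\|#1\|}
\newcommand{\re}{\operatorname{Re}}

\title{Onsager's conjecture for the generalized SQG equations\\ with singular velocities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the Onsager exponent of the active scalar equations on $\T$ whose velocity is an odd multiplier of order $\de\in(0,2]$, $\de\neq1$. It equals $\frac13\min(2\de,1+\de)$. Below it, H\"older continuous weak solutions join any two smooth states of zero mean. Above it, a quadratic invariant is conserved.
\end{abstract}

\maketitle

\section{Introduction}
Consider the active scalar equation for a mean-zero function $\theta=\theta(x,t):\T\times[0,T]\to\R$:
\begin{equation}\label{gsqg}\tag{gSQG}
\begin{cases}
\pa_t\theta+u\cdot\na\theta=-\nu\La^\ga\theta,\\
u=\na^\perp\Ga\theta,\qquad \widehat{\Ga\theta}(k)=g(k)\hat\theta(k).
\end{cases}
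\end{equation}
Here $\T=(\R/2\pi\Z)^2$, $\La=(-\De)^{\frac12}$ and $\nu\ge0$. The symbol $g\not\equiv0$ is real, even, smooth on $\R^2\setminus\{0\}$ and homogeneous of degree $\de-1$, so that $\theta\mapsto u$ is an odd multiplier of order $\de$. The main example is the generalized surface quasi-geostrophic family $\Ga=\La^{\de-1}$, which contains the Euler equation ($\de=-1$) and SQG ($\de=0$). We study \emph{singular velocities}, which are rougher than the scalar they carry. Throughout\footnote{For $\Ga=\La^{\de-1}$ and $\de=1$ the nonlinearity vanishes identically.}
\[
\de\in(0,1)\cup(1,2],\qquad s=\min(\de,1),\qquad
\al_*=\frac{\de+s}3=\min\Big(\frac{2\de}3,\frac{1+\de}3\Big).
\]
Write $\{f,f'\}=\na^\perp f\cdot\na f'$ and
\[
Q(f,f')=\De^{-1}\big(\{\Ga f,f'\}+\{\Ga f',f\}\big),\qquad\text{so that}\quad u\cdot\na\theta=\tfrac12\De Q(\theta,\theta).
\]
By Lemma \ref{lem:Q}, $Q$ is bounded from $C^\al\times C^\al$ to $C^0$ when $\al>\frac s2$. This leads to the following form of the usual commutator definition.\footnote{If $\al>\de/2$, the product of $\theta\in C^\al$ and $u\in C^{\al-\de}$ is well defined, and the definition says that $\pa_t\theta+\na\cdot(\theta u)=-\nu\La^\ga\theta$ in distributions.}

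\begin{defn}
Let $\al>\frac s2$. A mean-zero $\theta\in L^2(0,T;C^\al(\T))$ is a weak solution of \eqref{gsqg} if $\pa_t\theta+\frac12\De Q(\theta,\theta)+\nu\La^\ga\theta=0$ in the sense of distributions on $\T\times(0,T)$.
\end{defn}

\begin{thm}\label{thm}
Let $\frac s2<\al<\al_*$, $\nu\ge0$ and $0<\ga<1+\de-\al$. For every $T>0$ and all smooth mean-zero $\theta_{\rm in},\theta_{\rm out}$, there is a weak solution $\theta\in C([0,T];C^\al(\T))$ of \eqref{gsqg} with
\[
\theta(0)=\theta_{\rm in},\qquad\theta(T)=\theta_{\rm out}.
\]
\end{thm}

Such solutions can be concatenated. Hence every smooth datum has infinitely many global solutions in $C_tC^\al_x$, and there are nonzero solutions in this class with compact support in time. For $\nu=0$ neither the Hamiltonian $\int\theta\,\Ga\theta$ nor any $L^p$ norm is conserved in general. Theorem \ref{thm2} below shows that $\al_*$ cannot be raised.

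\begin{rem}
The generalized Onsager conjecture predicts that solutions are flexible up to the regularity at which a conservation law sets in. For SQG it was formulated by Buckmaster, Shkoller and Vicol \cite{BSV}, who constructed the first non-conservative solutions. Other constructions were given by Isett and Ma \cite{IM1} and, for steady states, by Cheng, Kwon and Li \cite{CKL}. The SQG case was settled by Dai, Giri and Radu \cite{DGR} and by Isett and Looi \cite{IL}, and the 2D Euler case by Giri and Radu \cite{GR}. Zhao \cite{Z} reached the exponent $\frac{2\de}3$ for odd multipliers of order $-1\le\de\le0$. For conservation above this exponent see \cite{IV,IM2}, and see \cite{DY} for a recent discussion. In all these cases the threshold is nonpositive. Integrable non-conservative SQG solutions were recently found in \cite{BJN}.

To our knowledge the range $\de>0$ was open, and no continuous solution with compact support in time was known for any odd multiplier. The H\"older solutions of \cite{IV} require a multiplier that is not odd. For the classical Cauchy problem with singular velocities, see \cite{CCCGW} (well-posedness for $\de<1$) and \cite{CJO} (ill-posedness in more singular regimes).
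\end{rem}

\begin{rem}
For $\nu>0$ the space $C^{1+\de-\ga}$ is scale invariant. When $1+\de-\al_*\le\ga<1+\de-\frac s2$, Theorem \ref{thm} therefore gives non-uniqueness in every supercritical H\"older space.
\end{rem}

We now explain the proof informally. Take a wave $W=ae^{i\phi}+\text{c.c.}$ with $|\na\phi|\sim\mu$, where $a$ and $\na\phi$ vary at frequency $\la\ll\mu$. Since $\Ga W\approx g(\na\phi)W$ and $\{W,W\}=0$, the top order self-interaction vanishes. What remains is
\begin{equation}\label{heur}
\{\Ga W,W\}\approx\operatorname{div}\operatorname{div}\big(a^2\,\na^\perp\phi\otimes(\na g)(\na\phi)\big)
+\big(ia^2\{g(\na\phi),\phi\}e^{2i\phi}+\text{c.c.}\big).
\end{equation}
Our starting point is the idea of \cite{CKL}. One records the error as a single frequency-localized \emph{scalar}, and cancels it with the first term of \eqref{heur}, taking $a^2$ to be a constant plus a Riesz-type transform of the error.

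Two difficulties appear when $\de>0$. First, the interaction $\{\Ga W,\theta_n\}$ with the previous iterate is too large to be an error. We put it in the eikonal equation, so our waves are dispersive.

Second, after applying $\De^{-1}$, the oscillatory term of \eqref{heur} is smaller than the first term only by a factor $\la/\mu$. The first term has size $\mu^{\de-1-2\al}$ when $a\sim\mu^{-\al}$, so this gain restricts the iteration to $\al\le\de/2$. The restriction is harmless for $\de\le0$, but $\de/2<\al_*$ for $0<\de<2$. One would like to remove the term by adding a second harmonic, as in a Stokes expansion. This requires dividing by $\{\theta_n,\phi\}$, which has zeros. The main new observation is that $\theta_n$ is itself close to one sinusoid, and that reflection symmetry about its crests makes $\{g(\na\phi),\phi\}$ divisible by $\{\theta_n,\phi\}$, up to an acceptable error (Lemma \ref{lem:phase}). Closeness to a sinusoid is thus part of our induction.

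Several other tools are borrowed. Lemma \ref{lem:leib} is a version of the microlocal lemmas of \cite{IV,IM1}, and the double divergence form goes back to \cite{BSV,IM1}. Different directions are separated in time by a low frequency corrector, as in \cite{CL,GR}. As observed for SQG in \cite{BHP}, growth of the velocity along the iteration makes material derivatives unnecessary.

Our second result is the matching conservation law. Its proof, in Appendix \ref{app:rig}, follows the flux method of \cite{CET,CCFS,IV}.

\begin{thm}[Rigidity]\label{thm2}
Let $\nu=0$ and $\al>\al_*$, and let $\theta\in L^3(0,T;C^\al(\T))$ be a weak solution of \eqref{gsqg}. If $\de<1$, then $\int\theta\,\Ga\theta\,dx$ is constant for a.e.\ $t$. If $\de>1$, then $\int\theta^2dx$ is constant for a.e.\ $t$.
\end{thm}

We do not treat the endpoint $\al=\al_*$. For $\de<1$ we also leave open whether the $L^2$ norm can vary for solutions regular enough to conserve the Hamiltonian.

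\subsection*{Notations}
We write $\xi^\perp=(-\xi_2,\xi_1)$ and $D=-i\na$. Homogeneous multipliers, including $\De^{-1}$, vanish on the zero mode. For $N=1,2,4,\dots$, $P_N$ is a smooth Littlewood--Paley projection to $N/2\le|k|\le2N$. For mean-zero $f$ we set
\[
\norm f_{C^\al}=\sup_NN^\al\norm{P_Nf}_\infty,\qquad\norm f_X=\sum_NN^s\norm{P_Nf}_\infty .
\]
Fix a real radial $\varpi\in C_c^\infty(\R^2)$, supported in $|\xi|\le\frac18$ and equal to $1$ on $|\xi|\le\frac1{16}$, and put $P_{\le\mu}=\varpi(D/\mu)$. The constants in $\lesssim$ and $\sim$ may depend on the data of Theorem \ref{thm} and on the exponents $\be,b,\eta$ below. They never depend on $n$, $\la_0$ or $M$.

\section{Proof of Theorem \ref{thm}}
We measure the failure of $\theta$ to be a solution by the scalar
\[
q[\theta]=\De^{-1}(\pa_t+\nu\La^\ga)\theta+\tfrac12Q(\theta,\theta).
\]
Let $f=(1-\frac tT)\theta_{\rm in}+\frac tT\theta_{\rm out}$. With the parameters in \eqref{par}, we construct real mean-zero functions $\theta_n$ on $\T\times[0,T]$ with the following properties.
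\begin{itemize}
\item[(H1)] $\theta_n$ is Lipschitz in time, has spatial Fourier support in $\{|k|\le C_0\la_n\}$, and equals $P_{\le\la_n}f$ at $t=0$ and $t=T$.
\item[(H2)] $\norm{q[\theta_n](t)}_\infty\le\ep_n\ka_{n+1}$ for a.e.\ $t$.
\item[(H3)] For each $t_0\in[0,T]$ there are functions $Z:\T\to\mathbb C$ (of zero mean), $e_0:\T\to\R$ and $e:\T\to\R^2$, each bounded by $C_0$ and with Fourier support in $\{|k|\le C_0\la_n\}$, such that
\begin{gather}
\norm{\na Z-i\la_neZ}_\infty+\norm{\na e_0}_\infty+\norm{\na e}_\infty\le\si_n\la_n,\qquad
\norm{\Ga Z-\la_n^{\de-1}e_0Z}_\infty\le\si_n\la_n^{\de-1},\label{H3a}\\
\norm{\theta_n(t)-2h_n\re Z}_X\le\si_nh_n\la_n^s\qquad\text{for }t\in[0,T],\ |t-t_0|\le\tau_n.\label{H3b}
\end{gather}
\end{itemize}
Property (H3) says that, over short times, the derivatives of $\theta_n$ are close to those of one frozen, slowly modulated sinusoid.

\begin{proof}[Proof of Theorem \ref{thm}]
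Fix $\la_0$ as in Proposition \ref{prop:step}. This choice does not depend on $M\ge1$. Put $\theta_0=P_{\le\la_0}f$. If $M$ is large, (H1)--(H3) hold for $n=0$ with $Z$, $e_0$, $e$ equal to zero. Proposition \ref{prop:step} then produces all $\theta_n$, with $\norm{\theta_{n+1}-\theta_n}_\infty\lesssim h_{n+1}$. By the Fourier support condition,
\[
\norm{\theta_{n+1}-\theta_n}_{C_tC^\al_x}\lesssim M\la_{n+1}^{\al-\be}.
\]
So $\theta_n$ converges in $C([0,T];C^\al)$ to some $\theta$, which has the required end values by (H1). Lemma \ref{lem:Q} gives $Q(\theta_n,\theta_n)\to Q(\theta,\theta)$ uniformly. Since $2\be>s\ge\de-1$, we have $\ka_n\to0$, and so $q[\theta_n]\to0$ in $L^\infty$. Hence $\theta$ is a weak solution.
\end{proof}

\subsection*{Parameters}
Choose $\be\in(\al,\al_*)$ with $\ga<1+\de-\be$. Then $\frac s2<\be<s$. Choose $b>1$ so close to $1$ that
\begin{equation}\label{b}
b\ga\le1+\de-\be,\qquad\iota:=b(\de-1-2\be)+1+\frac{s-\be}b>0 .
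\end{equation}
This is possible because $\iota=3(\al_*-\be)$ at $b=1$. Fix $0<\eta<\min(\frac{s-\be}b,\frac\iota{1+b})$ and put $J=\lceil4/\eta\rceil$. For a large integer $\la_0$ and $M\ge1$, set
\begin{equation}\label{par}
\begin{gathered}
\la_n=\lceil\la_0^{b^n}\rceil,\qquad K_n=\frac{\la_{n+1}}{\la_n},\qquad h_n=M\la_n^{-\be},\qquad\ka_n=h_n^2\la_n^{\de-1},\\
\ep_n=K_n^{-\eta},\qquad\si_n=K_n^{\eta-\frac{s-\be}b},\qquad\om_n=h_n\la_n^{1+\de}K_n^{\de-s},\qquad\tau_n=\frac T{\lceil T\om_n/\ep_n\rceil}.
\end{gathered}
\end{equation}
The relations among these quantities that we use are listed in Appendix \ref{app:par}.

Let $l_1,\dots,l_p\in\Z^2$ be the directions of Lemma \ref{lem:alg}, which depend only on $g$. Fix real $\chi_1,\dots,\chi_p\in C_c^\infty(0,1)$ with disjoint supports and $\int\chi_j^2=1$. Finally put
\[
C_0=1+\max_j\big(2|l_j|+|g(l_j)|+2\norm{\chi_j}_\infty\big).
\]

\section{Construction of $\theta_{n+1}$}\label{sec3}
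Assume (H1)--(H3) at level $n$. We drop the index $n$ from $\theta,\la,K,h,\ep,\si,\om,\tau$, and write
\[
\mu=\la_{n+1}=K\la,\qquad h_+=h_{n+1}=K^{-\be}h,\qquad\ka=\ka_{n+1}=h_+^2\mu^{\de-1},\qquad L=\log\la .
\]
Divide $[0,T]$ into intervals of length $\tau$. We work on one of them, $I=[t_0,t_0+\tau]$, and use the rescaled time $\ts=(t-t_0)/\tau\in[0,1]$. The notation
\begin{center}
\boxed{F=O(A)\quad\text{means}\quad\norm{\na^kF}_{L^\infty(\T\times I)}\le C_kA\la^k\ \text{ for every }k\ge0}
\end{center}
will be used with constants $C_k$ that are also independent of $I$. We perform a fixed finite number of operations, so finitely many largeness conditions on $\la_0$ suffice. We impose them as needed.

A function with Fourier support in $\{|k|\lesssim\la\}$ is $O(\norm F_\infty)$. The notation is compatible with products and with composition of $O(1)$ functions with smooth functions. If $F=O(A)$, then $\norm{P_NF}_\infty\lesssim_kA\min(1,(\la/N)^k)$ for all $k$. Summing over $N$ shows that a smooth homogeneous multiplier of degree $d$ maps $O(A)$ to $O(\la^dA)$ if $d>0$, and to $O(LA)$ if $d=0$. It also shows that $(1-P_{\le\mu})F=O(K^{-2}A)$.

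Let $Z=z_1+iz_2$, $e_0$ and $e$ be given by (H3) at $t_0$. Since $\si\le1$, we have $\norm\theta_X\lesssim h\la^s$. Since $s\le1$ and $s\le\de$, \eqref{H3a} and \eqref{H3b} give on $I$
\begin{equation}\label{UV}
U:=\frac{\na^\perp\Ga\theta}{h\la^\de}=-2e_0z_2e^\perp+O(\si),\qquad
V:=\frac{\na^\perp\theta}{h\la}=-2z_2e^\perp+O(\si).
\end{equation}
In particular $U,V=O(1)$.

\subsection{The waves and their leading order interaction}
For a symbol $\mathfrak n$ on $\R^2\times\R^2$, let
\[
T_{\mathfrak n}(F,F')=\sum_{k,k'}\mathfrak n\Big(\frac k\mu,\frac{k'}\mu\Big)\hat F(k)\overline{\hat F'(k')}\,e^{i(k-k')\cdot x}.
\]

\begin{lemm}[Leibniz rule for a curved phase]\label{lem:leib}
Let $\phi$ be real, with $e^{i\phi}$ periodic and $\xi:=\na\phi/\mu=O(1)$. Let $a,a'=O(1)$. For fixed $\mathfrak m\in C_c^\infty(\R^2)$ and $\mathfrak n\in C_c^\infty(\R^4)$,
\[
\mathfrak m(D/\mu)(ae^{i\phi})=\big(\mathfrak m(\xi)a+O(K^{-1})\big)e^{i\phi},\qquad
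T_{\mathfrak n}(ae^{i\phi},a'e^{i\phi})=\mathfrak n(\xi,\xi)\,a\overline{a'}+O(K^{-1}).
\]
\end{lemm}

\begin{proof}
Put $F_a(x,y,v)=a(x-v)\exp\big(-iy\cdot\int_0^1\xi(x-\varsigma v)\,d\varsigma\big)$. Then
\[
(ae^{i\phi})(x-y/\mu)=e^{i\phi(x)}F_a(x,y,y/\mu),\qquad|\na_x^k\na_vF_a|\lesssim_k\la^{k+1}(1+|y|)^{k+1}.
\]
Hence
\[
\big|\na_x^k\big(F_a(x,y,y/\mu)-a(x)e^{-iy\cdot\xi(x)}\big)\big|\lesssim_kK^{-1}\la^k(1+|y|)^{k+2}.
\]
Write $\mathfrak m(\zeta)=\int\check{\mathfrak m}(y)e^{-iy\cdot\zeta}dy$ with $\check{\mathfrak m}$ Schwartz. Then $\mathfrak m(D/\mu)F(x)=\int\check{\mathfrak m}(y)F(x-y/\mu)dy$, and the first claim follows. For the second, write $\mathfrak n(\zeta,\zeta')=\iint\check{\mathfrak n}(y,y')e^{-iy\cdot\zeta+iy'\cdot\zeta'}dydy'$. The left side equals $\iint\check{\mathfrak n}(y,y')F_a(x,y,y/\mu)\overline{F_{a'}(x,y',y'/\mu)}\,dydy'$, and the same estimate applies to each factor.
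\end{proof}

The next lemma constructs the phase and carries out the division mentioned in the introduction.

\begin{lemm}[Division Lemma]\label{lem:phase}
Fix $l\in\Z^2\setminus\{0\}$ with $g(l)\ne0$. There are real periodic functions $\varphi$ and $c$ on $\T\times I$ with
\begin{equation}\label{phic}
\varphi,\ \pa_\ts\varphi,\ c,\ \pa_\ts c=O(\ep),
\end{equation}
such that $\phi=\mu\,l\cdot x+K\varphi$ satisfies
\begin{align}
\pa_t\phi+\{\Ga\theta,\phi\}-g(\na\phi)\{\theta,\phi\}&=O(\tau^{-1}),\label{eik}\\
\{g(\na\phi),\phi\}-2(2^{\de-1}-1)\frac ch\,g(\na\phi)\{\theta,\phi\}&=O(\si\la\mu^\de).\label{div}
\end{align}
\end{lemm}

\begin{proof}
We have $\na\phi=\mu(l+\la^{-1}\na\varphi)$. By the definition of $\om$, the left side of \eqref{eik} equals
\[
\frac K\tau\Big(\pa_\ts\varphi+\tau\om\,H(U,V,l+\la^{-1}\na\varphi)\Big),\qquad
H(U,V,\xi)=\big(K^{s-\de}U-K^{s-1}g(\xi)V\big)\cdot\xi .
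\]
The coefficients $K^{s-\de}$ and $K^{s-1}$ are at most $1$, and $\tau\om\le\ep$. Define
\[
\varphi_0=0,\qquad\varphi_{i+1}=-\tau\om\int_0^\ts H(U,V,l+\la^{-1}\na\varphi_i).
\]
By induction, for $i\le J$ the functions $\varphi_i$ and $\pa_\ts\varphi_i$ are $O(\ep)$, while $\varphi_{i+1}-\varphi_i$ and its $\ts$ derivative are $O(\ep^{i+1})$. In particular the last argument of $H$ stays close to $l$. Take $\varphi=\varphi_J$. The left side of \eqref{eik} is then $K\tau^{-1}\pa_\ts(\varphi_J-\varphi_{J+1})$. Since $K\ep^J\le1$, \eqref{eik} holds.

To prove \eqref{div}, regard $z=(z_1,z_2,e_0,e)$ as a variable in the ball $B=\{|z|\le3C_0\}\subset\R^5$, and let $\cD=z_1\pa_{z_2}-z_2\pa_{z_1}$. By \eqref{H3a}, $\la^{-1}\na z_1=-z_2e+O(\si)$ and $\la^{-1}\na z_2=z_1e+O(\si)$, while $\la^{-1}\na e_0$ and $\la^{-1}\na e$ are $O(\si)$. So for any $F$ with bounded derivatives on $B$,
\begin{equation}\label{chain}
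\la^{-1}\na\big[F(z(x))\big]=e\,(\cD F)(z(x))+O(\si).
\end{equation}
Now run the same iteration on $[0,1]\times B$:
\[
\Phi_0=0,\qquad\Phi_{i+1}(\ts,z)=-\tau\om\int_0^\ts H\big(-2e_0z_2e^\perp,\,-2z_2e^\perp,\,l+e\,\cD\Phi_i\big).
\]
For $i\le J$, all $z$ derivatives of $\Phi_i$ and $\pa_\ts\Phi_i$ are $\lesssim\ep$. Since $z(x)$ does not depend on time, \eqref{UV} and \eqref{chain} give by induction
\[
\varphi_i=\Phi_i(\ts,z(x))+O(\si).
\]

Each $\Phi_i$ is odd in $z_2$. Indeed, $\cD$ reverses parity in $z_2$, and $H$ is linear in $(U,V)$. Therefore $G=g(l+e\,\cD\Phi_J)$ is even in $z_2$ and $\cD G$ is odd. It follows that
\[
\cD G=z_2G_1,\qquad G_1=\int_0^1(\pa_{z_2}\cD G)(\ts,z_1,\varsigma z_2,e_0,e)\,d\varsigma,
\]
and all $z$ derivatives of $G_1$ and $\pa_\ts G_1$ are $\lesssim\ep$.

We have $g(\na\phi)=\mu^{\de-1}(G(\ts,z(x))+O(\si))$, and \eqref{UV} says that $\na\theta=h\la(-2z_2e+O(\si))$. By \eqref{chain},
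\[
\na\big[g(\na\phi)\big]=\la\mu^{\de-1}\big(z_2e\,G_1+O(\si)\big)=-\frac{\mu^{\de-1}G_1}{2h}\na\theta+O(\si\la\mu^{\de-1}).
\]
Rotating this identity and taking the inner product with $\na\phi$ gives \eqref{div} with
\[
c=-\frac{G_1(\ts,z(x))}{4(2^{\de-1}-1)\,g(l+\la^{-1}\na\varphi)} .
\]
The denominator is bounded away from zero because $\de\ne1$ and $g(l)\ne0$. So $c$ satisfies \eqref{phic}.
\end{proof}

Given such an $l$ and a real amplitude $a=O(1)$, define the wave
\begin{equation}\label{wave}
\begin{gathered}
W^l[a]=\sum_{m=\pm1,\pm2}W_m,\qquad W_m=\varpi(D/\mu-ml)\big(a_me^{im\phi}\big),\\
a_{\pm1}=h_+a,\qquad a_{\pm2}=\frac ch\,a_1^2=h_+K^{-\be}c\,a^2 .
\end{gathered}
\end{equation}
It is real, since $W_{-m}=\overline{W_m}$. The non-oscillatory part of $\frac12Q(W^l[a],W^l[a])$ is $\ka\,\cS_l(a)$, where
\[
\cS_l(a)=\ka^{-1}\big(Q(W_1,W_{-1})+Q(W_2,W_{-2})\big).
\]
Let $\cM_l$ be the multiplier with symbol $M_l(k)=(k\cdot l^\perp)(k\cdot\na g(l))/|k|^2$.

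\begin{lemm}\label{lem:low}
Put $\cS_l'(a)=\cS_l(a)-\cM_l(a^2)$. If $a,a'=O(1)$ are real and $a-a'=O(A)$, then
\[
\cS_l'(a)=O(\ep L),\qquad\cS_l'(a)-\cS_l'(a')=O(\ep LA).
\]
\end{lemm}

\begin{proof}
By \eqref{Qdiv} and the homogeneity of $g$, for $m=1,2$,
\[
Q(W_m,W_{-m})=\mu^{\de-1}\De^{-1}\operatorname{div}\operatorname{div}T_{\mathfrak n_m}(a_me^{im\phi},a_me^{im\phi}),
\]
with the matrix-valued symbol
\[
\mathfrak n_m(\zeta,\zeta')=\varpi(\zeta-ml)\varpi(\zeta'-ml)\,\zeta^\perp\otimes\int_0^1\na g(\varsigma\zeta+(1-\varsigma)\zeta')\,d\varsigma\ \in C_c^\infty(\R^4).
\]
We have $\na\phi/\mu=l+O(\ep)$ and $K^{-1}\le\ep$. By Lemma \ref{lem:leib}, the bilinear map
\[
(a,a')\mapsto T_{\mathfrak n_1}(ae^{i\phi},a'e^{i\phi})-aa'\,l^\perp\otimes\na g(l)
\]
sends $O(1)\times O(1)$ to $O(\ep)$. Moreover $\De^{-1}\operatorname{div}\operatorname{div}(a^2l^\perp\otimes\na g(l))=\cM_l(a^2)$.

For $m=2$, the same lemma shows that $(a,a')\mapsto T_{\mathfrak n_2}(ae^{2i\phi},a'e^{2i\phi})$ sends $O(1)\times O(1)$ to $O(1)$. It is applied to $a_2/h_+=K^{-\be}ca^2$, which is $O(\ep)$ and changes by $O(\ep A)$ when $a$ is replaced by $a'$. Both claims now follow from bilinearity, since $\De^{-1}\operatorname{div}\operatorname{div}$ costs a factor $L$.
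\end{proof}

\subsection{Matching the error}
The following lemma extends the algebraic lemma of \cite{CKL} to our symbols.

\begin{lemm}\label{lem:alg}
There are $l_1,\dots,l_p\in\Z^2\setminus\{0\}$ with $g(l_j)\ne0$, and multipliers $\cA_j$ with real, even, smooth symbols of degree $0$, such that $\sum_j\cM_{l_j}\cA_j\rho=\rho$ for all mean-zero $\rho$.
\end{lemm}

\begin{proof}
We claim that for each unit vector $k$ there is $l\in\Z^2\setminus\{0\}$ with $g(l)M_l(k)\ne0$. Otherwise, by homogeneity and continuity, $k\cdot\na(g^2)=0$ off the line $\R k$. Then $g$ is constant on every line parallel to $k$ that misses the origin. Being even and homogeneous, $g(\xi)$ is a nonzero multiple of $|\xi\cdot k^\perp|^{\de-1}$. For $\de\in(0,1)\cup(1,2]$ this is not smooth at $\xi=k$, a contradiction.

By compactness, finitely many such directions satisfy $\sum_jM_{l_j}^2>0$ on the unit circle. Let $\cA_j$ have the symbol $M_{l_j}/\sum_iM_{l_i}^2$.
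\end{proof}

For $\Ga=\La^{\de-1}$ the two directions $(1,0)$ and $(1,1)$ suffice.

We look for a real mean-zero $\rho=\rho(x)$ and a real mean-zero $r=r(x,\ts)$, and set
\begin{equation}\label{pert}
a^j=\chi_j(\ts)\sqrt{1+\cA_j\rho},\qquad W=\sum_{j=1}^pW^{l_j}[a^j],\qquad w=\tau\ka\,\De r .
\end{equation}
At each time at most one term of $W$ is nonzero. The non-oscillatory part of $q[\theta+w+W]$ is therefore
\begin{equation}\label{qlow}
q_{\rm low}=q[\theta]+\De^{-1}(\pa_t+\nu\La^\ga)w+Q(\theta,w)+\tfrac12Q(w,w)+\ka\sum_j\cS_{l_j}(a^j).
\end{equation}

\begin{prop}\label{prop:match}
One can choose $\rho$ and $r$ with the following properties. We have $|\cA_j\rho|\le\frac12$ and $a^j,\pa_\ts a^j,r=O(1)$. The function $r$ is Lipschitz in time, vanishes at $\ts=0$ and $\ts=1$, and has Fourier support in $\{|k|\le\mu/8\}$. Finally $q_{\rm low}=O(\ka K^{-2})$.
\end{prop}

\begin{proof}
By (H1) and (H2), $R:=q[\theta]/\ka$ has Fourier support in $\{|k|\le2C_0\la\}$ and $R=O(\ep)$. Given a real mean-zero $E=E(x,\ts)$ with $E=O(\ep^{1/2})$, define
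\begin{equation}\label{rhor}
\rho=-\int_0^1(R+E)\,d\ts,\qquad r=-\int_0^\ts\Big(R+E+\sum_j\chi_j^2\cM_{l_j}\cA_j\rho\Big).
\end{equation}
By Lemma \ref{lem:alg} and $\int\chi_j^2=1$, $r$ vanishes at both endpoints. Both $\cA_j\rho$ and $r$ are $O(\ep^{1/2}L)$, which gives the stated bounds on $\cA_j\rho$, $a^j$ and $r$.

The operator $\cM_l$ annihilates constants, so $\cM_{l_j}((a^j)^2)=\chi_j^2\cM_{l_j}\cA_j\rho$. Also $\De^{-1}\pa_tw=\ka\,\pa_\ts r$. Inserting \eqref{rhor} in \eqref{qlow} gives
\[
q_{\rm low}=\ka\big(\cN(E)-E\big),\qquad
\cN(E)=\tau Q(\theta,\De r)+\tfrac12\tau^2\ka\,Q(\De r,\De r)+\nu\tau\La^\ga r+\sum_j\cS'_{l_j}(a^j).
\]
By Lemmas \ref{lem:low} and \ref{lem:Qr} and by \eqref{C3}, $\cN(E)=O(\ep L^2)$.

Suppose also that $E'=O(\ep^{1/2})$ and $E-E'=O(A)$. The corresponding differences of $r$ and of $a^j$ are $O(LA)$, and the same lemmas give $\cN(E)-\cN(E')=O(\ep L^3A)$. Since $\ep L^3\le\ep^{1/2}$,
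\[
\cN(E)=O(\ep^{1/2}),\qquad\cN(E)-\cN(E')=O(\ep^{1/2}A).
\]
Put $E_0=0$ and $E_{i+1}=P_{\le\mu}\cN(E_i)$. For $i\le J$ we get $E_i=O(\ep^{1/2})$ and $E_{i+1}-E_i=O(\ep^{(i+1)/2})$. Take $E=E_J$. Then $r$ has the stated Fourier support. Since $\ep^{J/2}\le K^{-2}$,
\[
\cN(E_J)-E_J=(E_{J+1}-E_J)+(1-P_{\le\mu})\cN(E_J)=O(K^{-2}).\qedhere
\]
\end{proof}

We carry this out on every interval $I$. Both $w$ and $W$ vanish at the endpoints, so they patch together to functions on $\T\times[0,T]$ that are Lipschitz in time. Define
\begin{equation}\label{new}
\theta_{n+1}=\theta_n+w+W+f_n,\qquad f_n=(P_{\le\mu}-P_{\le\la})f .
\end{equation}

\section{Error estimates for $q[\theta_{n+1}]$}\label{sec4}

\begin{prop}\label{prop:step}
There is $\la_*$, independent of $n$ and of $M\ge1$, for which the following holds. If $\la_0\ge\la_*$ and $\theta_n$ satisfies {\rm(H1)--(H3)}, then the function \eqref{new} satisfies {\rm(H1)--(H3)} at level $n+1$, and $\norm{\theta_{n+1}-\theta_n}_\infty\lesssim h_{n+1}$.
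\end{prop}

\begin{proof}
Property (H1) holds by construction. Since $r=O(1)$, \eqref{C4} gives
\begin{equation}\label{west}
\norm w_\infty\lesssim\frac hK,\qquad\norm{\na w}_\infty\lesssim\frac{h\la}K,\qquad
\norm{\na\Ga w}_\infty\lesssim\frac{h\la^\de}K,\qquad\norm w_X\lesssim\frac{h\la^s}K .
\end{equation}
Since $f$ is smooth, each space-time derivative of $f_n$ is $\lesssim_k\la^{-k}$ for every $k$. Together with $\norm W_\infty\lesssim h_+$ and $h/K\le h_+$, this bounds $\theta_{n+1}-\theta_n$.

Fix a time. Let $l,\phi,c,a,W_m$ refer to the one wave that is active then, if there is one. We have
\[
q[\theta+w+W]=q_{\rm low}+\De^{-1}(F_T+F_O+F_C+F_D),
\]
where
\begin{align*}
F_T&=\pa_tW+\{\Ga\theta,W\}+\{\Ga W,\theta\},&
F_O&=\sum_{m+m'\ne0}\{\Ga W_m,W_{m'}\},\\
F_C&=\{\Ga w,W\}+\{\Ga W,w\},&
F_D&=\nu\La^\ga W .
\end{align*}
The Fourier supports of these four terms lie within distance $\mu/4$ of the points $m\mu l$, $1\le|m|\le4$. So $\De^{-1}$ gains $\mu^{-2}$ on them in $L^\infty$. We will show that
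\begin{equation}\label{goal}
\norm{F_T+F_O}_\infty+\norm{F_C}_\infty+\norm{F_D}_\infty\lesssim\si\ka\la\mu .
\end{equation}
By \eqref{C2}, any term bounded by $h_+/\tau$ is acceptable.

Apply Lemma \ref{lem:leib} with the phase $m\phi$, noting that $\varpi(m\na\phi/\mu-ml)=1$. With $h^{(\pm1)}=h_+$ and $h^{(\pm2)}=K^{-\be}h_+$, we obtain $W_m=A_me^{im\phi}$ and $\Ga W_m=B_me^{im\phi}$, where
\begin{equation}\label{AB}
A_m=a_m+O(K^{-1}h^{(m)}),\qquad B_m=g(m\na\phi)a_m+O(K^{-1}\mu^{\de-1}h^{(m)}).
\end{equation}

\medskip
\noindent\texttt{Transport error.}
By \eqref{phic}, $\pa_ta_m=O(h_+/\tau)$ and $\pa_t\phi=O(\ep K/\tau)$. Lemma \ref{lem:leib}, applied to the amplitude $\pa_ta_m+ima_m\pa_t\phi$, gives
\[
\pa_tW_m=\big(ima_m\pa_t\phi+O(h_+/\tau)\big)e^{im\phi}.
\]
By \eqref{UV} and \eqref{AB},
\begin{align*}
\{\Ga\theta,W_m\}&=\big(ima_m\{\Ga\theta,\phi\}+O(h_+h\la^{1+\de})\big)e^{im\phi},\\
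\{\Ga W_m,\theta\}&=\big(-ima_m\,g(m\na\phi)\{\theta,\phi\}+O(h_+h\la^2\mu^{\de-1})\big)e^{im\phi}.
\end{align*}
Both remainders are $O(h_+\om)$, and $\om\le\tau^{-1}$. We add these identities and use \eqref{eik}. The main terms cancel for $m=\pm1$. For $m=\pm2$ we use $g(2\xi)=2^{\de-1}g(\xi)$. This gives
\begin{equation}\label{FT}
\Big\|F_T+\Big(2i(2^{\de-1}-1)a_2\,g(\na\phi)\{\theta,\phi\}e^{2i\phi}+\text{c.c.}\Big)\Big\|_\infty\lesssim\frac{h_+}\tau .
\end{equation}

\medskip
\noindent\texttt{Oscillatory error.}
Since $\{\phi,\phi\}=0$,
\[
\{\Ga W_m,W_{m'}\}=\Big(\{B_m,A_{m'}\}+im'A_{m'}\{B_m,\phi\}-imB_m\{A_{m'},\phi\}\Big)e^{i(m+m')\phi}.
\]
If $|m|=2$ or $|m'|=2$, this is $\lesssim K^{-\be}\ka\la\mu$. For $m=m'=1$, by \eqref{AB} the expression in parentheses equals
\[
ia_1\{g(\na\phi)a_1,\phi\}-ig(\na\phi)a_1\{a_1,\phi\}+O(\ka\la^2)=ia_1^2\{g(\na\phi),\phi\}+O(\ka\la^2).
\]
The case $m=m'=-1$ is its conjugate. As $\ka\la^2=K^{-1}\ka\la\mu$, we conclude that
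\begin{equation}\label{FO}
\Big\|F_O-\Big(ia_1^2\{g(\na\phi),\phi\}e^{2i\phi}+\text{c.c.}\Big)\Big\|_\infty\lesssim K^{-\be}\ka\la\mu .
\end{equation}
Recall that $a_2=ca_1^2/h$. The main terms of $F_T$ and $F_O$ therefore add up to $ia_1^2e^{2i\phi}$ times the left side of \eqref{div}, plus the conjugate. This sum is $\lesssim h_+^2\si\la\mu^\de=\si\ka\la\mu$. Since $K^{-\be}\le\si$, \eqref{FT} and \eqref{FO} give the bound on $F_T+F_O$ in \eqref{goal}.

\medskip
\noindent\texttt{Corrector and dissipation errors.}
By \eqref{west} and \eqref{C3},
\[
\norm{F_C}_\infty\lesssim\frac{h\la^\de}K\mu h_++\mu^\de h_+\frac{h\la}K\lesssim h_+\om\le\frac{h_+}\tau,\qquad
\norm{F_D}_\infty\lesssim\mu^\ga h_+\lesssim\frac{h_+}\tau .
\]
This proves \eqref{goal}.

\medskip
\noindent\texttt{Verification of (H2).}
Proposition \ref{prop:match} and \eqref{goal} give $\norm{q[\theta+w+W]}_\infty\lesssim\si\ka/K$. Since $\al<s$, we have $\norm{\theta+w+W}_{C^\al}\le\norm{\theta+w+W}_X\lesssim M\mu$. By Lemma \ref{lem:Q}, adding $f_n$ changes $q$ by $\lesssim_kM\mu\la^{-k}$ for every $k$. This is $\lesssim\si\ka/K$ for large $k$, because $\si\ka/K$ is at least $M^2$ times a fixed power of $\la$. Hence $\norm{q[\theta_{n+1}]}_\infty\lesssim\si\ka/K$, and (H2) follows from \eqref{C5}.

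\medskip
\noindent\texttt{Verification of (H3).}
Let $Z_+(t)=W_1(t)/h_+$, where $W_1$ is the first harmonic of the active wave, and let $Z_+(t)=0$ if no wave is active. Given $t_1\in[0,T]$, we use the functions
\[
Z_+(t_1),\qquad e_+=P_{\le\mu}\big(\na\phi(t_1)/\mu\big),\qquad e_{0,+}=P_{\le\mu}\,g\big(\na\phi(t_1)/\mu\big),
\]
with $e_+$ and $e_{0,+}$ equal to zero if no wave is active. They have the required Fourier support. The projections change $\na\phi/\mu$ and $g(\na\phi/\mu)$ by $O(K^{-2})$. By \eqref{phic} and \eqref{AB}, all three functions are bounded by $C_0$, and they satisfy \eqref{H3a} at frequency $\mu$ with $CK^{-1}$ in place of $\si_{n+1}$.

For every $t$, by \eqref{west} and \eqref{C1},
\[
\norm{\theta_{n+1}(t)-2h_+\re Z_+(t)}_X\lesssim h\la^s+K^{-\be}h_+\mu^s\lesssim K^{\be-s}h_+\mu^s .
\]
The function $Z_+$ is Lipschitz on $[0,T]$, with $\norm{\pa_tZ_+}_\infty\lesssim(1+\ep K)/\tau\lesssim K\om$. For $|t-t_1|\le\tau_{n+1}$, \eqref{C6} then gives $\norm{Z_+(t)-Z_+(t_1)}_X\lesssim K^{\be-s}\mu^s$.

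Thus \eqref{H3a} and \eqref{H3b} hold at level $n+1$ with $CK^{\be-s}$ in place of $\si_{n+1}$. By \eqref{C6}, $CK^{\be-s}\le\si_{n+1}$ when $\la_0$ is large.
\end{proof}

\appendix
\section{Estimates for the bilinear form}
We use a standard fact. Suppose that $\mathfrak n(\xi,\xi')$ is supported in $\{|\xi|\lesssim N,\ |\xi'|\lesssim N'\}$, and that $|\na_\xi^i\na_{\xi'}^j\mathfrak n|\lesssim_{i,j}AN^{-i}N'^{-j}$ for all $i,j$. We then say that $\mathfrak n$ has \emph{size} $A$. Rescaling and integrating by parts shows that its kernel has $L^1(\R^4)$ norm $\lesssim A$. Hence the bilinear operator with symbol $\mathfrak n$ maps $L^\infty(\T)\times L^\infty(\T)$ to $L^\infty(\T)$ with norm $\lesssim A$.

The symbol of $Q$, at input frequencies $\xi,\xi'$ and output frequency $k=\xi+\xi'\ne0$, is
\begin{equation}\label{Qsym}
\frac{(\xi^\perp\cdot\xi')\,(g(\xi)-g(\xi'))}{|k|^2}.
\end{equation}
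If the segment from $-\xi'$ to $\xi$ avoids the origin, then, $g$ being even, \eqref{Qsym} equals
\begin{equation}\label{Qdiv}
\frac{k\otimes k}{|k|^2}:\Big(\xi^\perp\otimes\int_0^1\na g\big(\varsigma\xi-(1-\varsigma)\xi'\big)\,d\varsigma\Big).
\end{equation}

\begin{lemm}\label{lem:Q}
For $N\le N'$,
\begin{equation}\label{Qdy}
\norm{Q(P_NF,P_{N'}F')}_\infty\lesssim N^sN'^{\,\de-1-s}\log(2N')\,\norm{P_NF}_\infty\norm{P_{N'}F'}_\infty .
\end{equation}
Consequently, for $\al>\frac s2$ the series $Q(F,F')=\sum_{N,N'}Q(P_NF,P_{N'}F')$ converges uniformly, and $\norm{Q(F,F')}_\infty\lesssim\norm F_{C^\al}\norm{F'}_{C^\al}$.
\end{lemm}

\begin{proof}
Multiply \eqref{Qsym} by smooth cutoffs to slightly larger annuli. If $N\le N'/64$, then $|k|\sim N'$, and the symbol has size
\[
\frac N{N'}\big(N^{\de-1}+N'^{\,\de-1}\big)\lesssim N^sN'^{\,\de-1-s}.
\]
If $N\sim N'$, split the symbol smoothly into the regions $|k|\ge N/200$ and $|k|\le N/100$. The first piece has size $N^{\de-1}$. By \eqref{Qdiv}, the second piece is a symbol of size $N^{\de-1}$ followed by second order Riesz transforms. These cost $\log(2N)$ on functions with frequencies $\lesssim N$. This proves \eqref{Qdy}.

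For the last claim we may assume $\al<s$. Summing over $N\le N'$ leaves $\sum_{N'}N'^{\,\de-1-2\al}\log(2N')$, which converges since $2\al>s\ge\de-1$.
\end{proof}

\begin{lemm}\label{lem:Qr}
In the setting of Section \ref{sec3}, if $r,r'=O(1)$, then
\[
Q(\theta,\De r)=O(h\la^{1+\de}L^2),\qquad Q(\De r',\De r)=O(\la^{3+\de}L^2).
\]
\end{lemm}

\begin{proof}
Let $\bar N=\max(N,N')$. Whatever the order of $N$ and $N'$, \eqref{Qdy} and Bernstein's inequality give
\[
\norm{\na^kQ(P_NF,\De P_{N'}r)}_\infty\lesssim_k\bar N^{k+1+\de-s}\log(2\bar N)\,N^s\norm{P_NF}_\infty\norm{P_{N'}r}_\infty .
\]
Now use $\bar N\le\la(1+N/\la)(1+N'/\la)$. For every $d\ge0$ we have $\sum_{N'}(1+N'/\la)^d\norm{P_{N'}r}_\infty\lesssim_dL$. The sum $\sum_N(1+N/\la)^dN^s\norm{P_NF}_\infty$ is $\lesssim_dh\la^s$ for $F=\theta$, and $\lesssim_d\la^{2+s}$ for $F=\De r'$. Both bounds follow.
\end{proof}

\section{Conservation above the threshold}\label{app:rig}
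\begin{proof}[Proof of Theorem \ref{thm2}]
We may assume $\al<1+s$. For $N\ge1$ let $m(\xi)=\varpi(\xi/N)g(\xi)$ if $\de<1$, and $m(\xi)=\varpi(\xi/N)$ if $\de>1$. In both cases $m$ is real and even, and $|\na^im(\xi)|\lesssim_i|\xi|^{s-1-i}$ uniformly in $N$. Each Fourier coefficient of $\theta$ is absolutely continuous in time, and
\[
\frac d{dt}\int\theta\,m(D)\theta\,dx=-\Pi_N(\theta),\qquad\Pi_N(\theta)=\int Q(\theta,\theta)\,\De m(D)\theta\,dx .
\]
We claim that
\begin{equation}\label{flux}
|\Pi_N(\theta)|\lesssim N^{\de+s-3\al}\norm\theta_{C^\al}^3 .
\end{equation}
Since $3\al>\de+s$, the theorem follows by integrating in time and letting $N\to\infty$.

By Lemma \ref{lem:Q} it suffices to prove \eqref{flux} for trigonometric polynomials. Then $\Pi_N(\theta)$ is a constant multiple of
\[
\sum_{\xi_1+\xi_2+\xi_3=0}(\xi_1^\perp\cdot\xi_2)\,g_1m_3\,\hat\theta(\xi_1)\hat\theta(\xi_2)\hat\theta(\xi_3),\qquad g_i=g(\xi_i),\quad m_i=m(\xi_i).
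\]
On the set of summation, $\xi_1^\perp\cdot\xi_2$ is antisymmetric under permutations of $(\xi_1,\xi_2,\xi_3)$. Up to a constant factor, we may therefore replace $g_1m_3$ by
\[
\mathfrak d=\det\begin{pmatrix}1&g_1&m_1\\1&g_2&m_2\\1&g_3&m_3\end{pmatrix}
=(g_2-g_1)(m_3-m_2)-(m_2-m_1)(g_3-g_2).
\]

Localize to $|\xi_i|\sim N_i$. By symmetry assume $N_1\le N_2\le N_3$, so that $N_2\sim N_3$. If $N_3\ll N$, two columns of the matrix agree. If $N_1\gg N$, its last column vanishes. So only $N_1\lesssim N\lesssim N_3$ contributes.

Regard each factor as a symbol in $(\xi_1,\xi_2)$. As $g$ and $m$ are even, $g_3=g(\xi_2+\xi_1)$ and $m_3=m(\xi_2+\xi_1)$. The four differences $g_2-g_1$, $m_3-m_2$, $m_2-m_1$ and $g_3-g_2$ thus have the respective sizes
\[
N_1^{s-1}N_3^{\de-s},\qquad N_1N_3^{s-2},\qquad N_1^{s-1},\qquad N_1N_3^{\de-2}.
\]
Hence $(\xi_1^\perp\cdot\xi_2)\mathfrak d$ has size $N_1^{1+s}N_3^{\de-1}$, and
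\[
|\Pi_N(\theta)|\lesssim\norm\theta_{C^\al}^3\sum_{N_1\lesssim N}N_1^{1+s-\al}\sum_{N_3\gtrsim N}N_3^{\de-1-2\al}
\lesssim N^{\de+s-3\al}\norm\theta_{C^\al}^3 .\qedhere
\]
\end{proof}

\section{Bookkeeping of the parameters}\label{app:par}
We use the notation of Section \ref{sec3}. For large $\la_0$, \eqref{par} gives $K\sim\la^{b-1}$, $K_{n+1}\sim K^b$ and $\frac\ep2\le\tau\om\le\ep$. In particular, any fixed power of $L$ is at most $\ep^{-1/4}$. Since $\frac s2<\be<s\le1$ and $\eta<\frac{s-\be}b$,
\begin{equation}\label{C1}
K^{-1}\le K^{-\be}\le K^{\be-s}\le\ep\si,\qquad\ep\le1,\qquad\si\le1 .
\end{equation}

\noindent\texttt{Transport error.}
\begin{equation}\label{C2}
\frac{h_+}\tau\sim\frac{h_+\om}\ep=\frac{K^{\be-s}}\ep\,\ka\la\mu\le\si\ka\la\mu .
\end{equation}

\noindent\texttt{Matching and dissipation.} Using $2s\le1+\de$, $M\ge1$ and the first condition in \eqref{b},
\begin{equation}\label{C3}
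\tau h\la^{1+\de}\le\ep,\qquad\tau^2\ka\la^{3+\de}\le\ep^2K^{2s-\de-1-2\be}\le\ep^2,\qquad
\tau\la^\ga\le\tau\mu^\ga\lesssim\ep .
\end{equation}

\noindent\texttt{Size of the corrector.}
\begin{equation}\label{C4}
\tau\ka\la^2\le\ep hK^{s-1-2\be}\le\frac hK .
\end{equation}

\noindent\texttt{New error.}
\begin{equation}\label{C5}
\frac{\si\ka/K}{\ep_{n+1}\ka_{n+2}}\sim K^{\eta-\frac{s-\be}b-1+b\eta-b(\de-1-2\be)}=K^{(1+b)\eta-\iota}\ll1 .
\end{equation}
This is where the full strength of $\be<\al_*$ is used.

\noindent\texttt{Closeness to a sinusoid.}
\begin{equation}\label{C6}
\tau_{n+1}K\om\le\frac{K\om_n}{\om_{n+1}}=K^{\be-\de}\Big(\frac K{K_{n+1}}\Big)^{\de-s}\lesssim K^{\be-s},\qquad
\si_{n+1}\sim K^{b\eta}K^{\be-s}.
\end{equation}

\end{document}
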